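\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\Ls}{\mathcal L_\sigma}
\newcommand{\err}{\mathfrak e}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Vortex spikes in water waves with vanishing surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ehrnstr\"om, Walsh, and Zeng constructed stationary water waves of finite energy whose vorticity is concentrated in a spike of width $\delta\ll1$. Their coefficient of surface tension $\alpha^2$ is fixed and positive, and they asked whether it can be taken to be zero. We study how much surface tension is needed. Under their hypotheses, the waves exist as soon as $\alpha$ exceeds an explicit multiple of $\delta^{-1}e^{-2/\delta}$. If the vorticity function is analytic, they exist for all $\alpha\in[0,1]$ outside a set of measure at most $\exp(-e^{(2-\eps)/\delta})$, but they do not exist when $0\le\alpha\le\exp(-e^{(2+\eps)/\delta})$. In particular, there is then no pure gravity wave near the spike.

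The obstruction is invisible at every order in $e^{-1/\delta}$. We detect it by continuing the free surface into the complex plane until it is governed by an Abel equation with a nonzero Stokes constant.
\end{abstract}
\maketitle

\section{Introduction}

A stationary flow of an ideal fluid of unit density in the layer
\[
\Omega=\{(x_1,x_2)\in\R^2:-1<x_2<1+\eta(x_1)\}
\]
obeys the Euler equations $(v\cdot\nabla)v+\nabla p+ge_2=0$ and $\nabla\cdot v=0$. The velocity $v$ is tangent to $\partial\Omega$, and on the free surface
\[
p=-\alpha^2\K(\eta),\qquad \K(\eta):=\big(\eta'/\sqrt{1+\eta'^2}\big)'.
\]
Here $g>0$ is the acceleration of gravity and $\alpha\ge0$ measures the surface tension. Solutions with $\alpha=0$ are called pure gravity waves.

We are concerned with flows $v=(-\Psi_{x_2},\Psi_{x_1})$ of finite energy whose vorticity is a given function $\delta^{-2}\gamma(\Psi)$ of the stream function. They solve the free boundary problem
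\begin{equation}\label{P}
\left\{\begin{aligned}
\delta^2\Delta\Psi&=\gamma(\Psi)&&\text{in }\Omega,\\
\Psi&=0&&\text{on }\partial\Omega,\\
\tfrac12|\nabla\Psi|^2+g\eta-\alpha^2\K(\eta)&=0&&\text{on }x_2=1+\eta(x_1).
\end{aligned}\right.
\end{equation}
For fixed $\alpha>0$ and small $\delta$, Ehrnstr\"om, Walsh, and Zeng \cite{EWZ} found solutions with $\Psi\approx U(\cdot/\delta)$, where $U$ is a ground state in the plane. At the end of \cite[Section~1.3]{EWZ} they raise the problem of removing the surface tension, and suggest that finer estimates might achieve this. We show that almost all of the surface tension can be removed, but not all of it.

\subsection{Main theorems}
The first two of the following hypotheses are those of \cite{EWZ}.
\begin{enumerate}[label=\rm(\Alph*)]
\item $\gamma\in C^k(\R)$ for an integer $k\ge2$, with $\gamma(0)=0$ and $\gamma'(0)=1$, and $U\in C^{k+2}(\R^2)$ is a nonzero radial solution of $\Delta U=\gamma(U)$ with $U,\nabla U\to0$ at infinity.
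\item The kernel of $-\Delta+\gamma'(U)$ in $H^2(\R^2)$ is spanned by $\partial_1U$ and $\partial_2U$.
\item $\gamma$ is real analytic near the closure of the range of $U$.
\end{enumerate}
By \cite[Proposition~3.1]{EWZ}, there is $\lambda\ne0$ such that
\begin{equation}\label{decay}
\lim_{r\to\infty}(-1)^jr^{1/2}e^r\partial_r^jU(r)=\lambda,\qquad 0\le j\le k+2.
\end{equation}
Set
\[
\alpha_*:=2\lambda^2g^{-1/2}\delta^{-1}e^{-2/\delta}.
\]
The leading-order stream function and surface are, as in \cite{EWZ},
\begin{align*}
\Psi_0&=U\big(\tfrac{x_1}\delta,\tfrac{x_2-\tau}\delta\big)-U\big(\tfrac{x_1}\delta,\tfrac{2-x_2-\tau}\delta\big)-U\big(\tfrac{x_1}\delta,\tfrac{2+x_2+\tau}\delta\big),\\
\eta_0&=-2\delta^{-2}(g-\alpha^2\partial_{x_1}^2)^{-1}\big[\partial_2U(\tfrac\cdot\delta,\tfrac1\delta)^2\big].
\end{align*}

\begin{theorem}[Existence]\label{T1}
Assume {\rm(A)} and {\rm(B)}, and let $\eps>0$. There are $C,\delta_0>0$ such that the following holds for $0<\delta<\delta_0$.
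\begin{enumerate}[label=\rm(\alph*)]
\item For every $\alpha\in[(1+\eps)\alpha_*,1/\delta]$, problem \eqref{P} has a solution that is even in $x_1$ and satisfies, for some $\tau$,
\begin{equation}\label{asym}
|\tau|+\|\Psi-\Psi_0\|_{H^{k+1}(\Omega)}+\|\eta\|_{H^{k+1/2}}\le\delta^{-C}e^{-2/\delta},\qquad
\|\eta-\eta_0\|_{H^k}\le\delta^{-C}e^{-3/\delta}.
\end{equation}
\item If {\rm(C)} also holds, the same is true for all $\alpha\in[0,1/\delta]$ outside a set of Lebesgue measure at most $\exp(-\delta^Ce^{2/\delta})$.
\end{enumerate}
\end{theorem}

For fixed $\alpha>0$, part (a) gives \cite[Theorem~1.1]{EWZ}, except that we do not track the powers of $\delta$.

The converse applies to a much wider class of solutions. Let $\eps_0\in(0,1)$ be a small constant, depending only on $\gamma$ and $U$, which is fixed in Lemma~\ref{L:real}. A solution $(\Psi,\eta)\in H^1_0(\Omega)\times H^2(\R)$ of \eqref{P} will be called a \emph{vortex spike} if
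\begin{equation}\label{spike}
\|\eta\|_{H^2}\le\tfrac14\quad\text{and}\quad\big\|\Psi-U\big(\tfrac{\cdot-x_*}\delta\big)\big\|_{L^\infty(\Omega)}\le\eps_0\quad\text{for some }x_*\in\R\times[-\tfrac12,\tfrac12].
\end{equation}
No symmetry is assumed. Such a $\Psi$ lies in $C^1(\overline\Omega)$, and the last condition in \eqref{P} is understood almost everywhere.

\begin{theorem}[Nonexistence]\label{T2}
Assume {\rm(A)--(C)}, and let $\eps>0$. For all sufficiently small $\delta$, there is no vortex spike with
\[
0\le\alpha\le\exp\big(-e^{(2+\eps)/\delta}\big).
\]
In particular, no pure gravity wave is a vortex spike.
\end{theorem}

The two theorems have the same inner exponent, which gives the following.

\begin{corollary}
Assume {\rm(A)--(C)}, and let $\mathcal E_\delta$ be the set of $\alpha\in[0,1]$ for which there is no vortex spike. Its outer measure satisfies
\[
\lim_{\delta\searrow0}\ \delta\log\log\frac1{|\mathcal E_\delta|}=2.
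\]
\end{corollary}

These results cover the model functions $\gamma(t)=t-|t|^mt$, $m\in\mathbb N$, of \cite{EWZ}, with $U$ the positive ground state. For odd $m$ one applies them to $t-t^{m+1}$. The two functions have the same vortex spikes, because in both cases $\Psi\ge0$ by the maximum principle. We do not decide whether Theorem~\ref{T2} holds without (C), nor whether waves exist at the resonant values of $\alpha$ discarded in Theorem~\ref{T1}(b).

\subsection{History and relation to the present results}
Capillary-gravity waves carrying a point vortex or a vortex patch were constructed by Shatah, Walsh, and Zeng \cite{SWZ}, and point vortices in finite depth were treated by Varholm \cite{Va}. Traveling waves with a point vortex also exist without surface tension; see Chen, Varholm, Walsh, and Wheeler \cite{CVWW}. The spikes of \cite{EWZ} differ from all of these in that the fluid is at rest at infinity, relative to the wave. Fan, Wang, and Zheng \cite{FWZ} have obtained vertical stacks of spikes with alternating signs. For analytic $\gamma$, Xu, Zhang, and Zhang \cite{XZZ} have continued the single spike globally in $\delta$. In both works, as in \cite{EWZ}, $\alpha>0$ is fixed.

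In the negative direction, Kozlov and Kuznetsov \cite{KK} excluded small gravity waves on a shear flow with a still surface, for a class of vorticity functions. There the vorticity function is fixed before the amplitude is taken small, whereas here both are determined by $\delta$.

Our proofs draw on several known ideas. The ansatz by reflections and the identity \eqref{balance} come from \cite{EWZ}. That this identity locates the spike nondegenerately was shown for fixed $\alpha$ in \cite{XZZ}. Theorem~\ref{T1}(b) combines optimal truncation in analytic norms, as in Neishtadt \cite{Ne}, with the avoidance of resonances used by Malchiodi and Montenegro \cite{MM}. The mechanism behind Theorem~\ref{T2} is known from the formal exponential asymptotics of slow potential flows; see Chapman and Vanden-Broeck \cite{CV} and, for point vortices, Shelton and Trinh \cite{ST}. Obstructions of this kind were found for model ordinary differential equations by Kruskal and Segur \cite{KS} and by Amick and McLeod \cite{AM}. Continuing an elliptic solution along complex characteristics, and a free surface by means of the Bernoulli condition, goes back to Lewy \cite{Le1,Le2}.

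\subsection{Heuristic discussion}
Nothing in this subsection is used in the proofs. The spike drives a weak current of speed $c(x_1)$ along the surface, with $\max c^2\approx4\lambda^2\delta^{-1}e^{-2/\delta}$. A short ripple of wave number $\xi$ can stand still on this current if $g-c^2|\xi|+\alpha^2\xi^2=0$. This has no root when $2\alpha\sqrt g>\max c^2$, which explains the value of $\alpha_*$.

For $0<\alpha<\alpha_*$, ripples are trapped above the spike, and they cause resonances at discrete values of $\alpha$. For $\alpha=0$ they escape to infinity, where $c\to0$, and their steepness grows like $c^{-3}$. A pure gravity spike must therefore emit no ripples at all.

Absence of ripples should mean that the surface continues far into the complex plane, almost to the branch point of the distance to the center of the spike. Near that point the Bernoulli condition reduces to
\begin{equation}\label{abel}
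\mathsf y\,(1-\mathsf y')=e^\xi .
\end{equation}
The formal solution $\mathsf y=e^\xi+e^{2\xi}+3e^{3\xi}+14e^{4\xi}+\cdots$ diverges and has positive coefficients. As a result, no true solution stays close to $e^\xi$ in a half-strip of width greater than $\pi$ centered on the negative axis. A vortex spike would produce such a solution.

\subsection{Plan}
Section~\ref{S2} rescales the problem and collects facts about $U$. Section~\ref{S3} solves the Dirichlet problem below a given surface, and Section~\ref{S4} studies the resonances. Section~\ref{S5} gives a priori estimates for an arbitrary vortex spike, which is continued into the complex plane in Section~\ref{S6}. Both theorems are proved in Section~\ref{S7}.

\subsection*{Notation}
We put $L=1/\delta$ and always take $L$ large. Constants may depend on $\gamma,U,g,\eps$, but not on $L$, $\alpha$, or the solution. The symbols $\lesssim$ and $\eqsim$ hide such constants, and $a\preceq b$ means $a\le L^Cb$. Terms $o(1)$ tend to zero uniformly as $L\to\infty$. We write $\|\cdot\|_j$ for the norm of $H^j(\R)$, defined by means of $\langle D\rangle=(1-\partial_x^2)^{1/2}$, where $D=-i\partial_x$.

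\section{Reformulation}\label{S2}

\subsection{Rescaling}
Let $x=Lx_1$, and let $y=L(1-x_2)$ be the scaled depth. Put $u(x,y)=\Psi(x_1,x_2)$ and $h(x)=-L\eta(x_1)$, and let
\[
\Omega_h=\{h(x)<y<2L\},\qquad S=\R\times(0,2L),\qquad G=g\delta^3,\qquad\sigma=\alpha^2\delta .
\]
Then \eqref{P} becomes
\begin{gather}
\Delta u=\gamma(u)\ \text{ in }\Omega_h,\qquad u=0\ \text{ on }\partial\Omega_h,\label{dir}\\
Gh-\sigma\K(h)=\tfrac12|\nabla u|^2\ \text{ on }y=h(x).\label{bern}
\end{gather}
If $u$ is a decaying function that vanishes on $\partial\Omega_h$, integration by parts gives
\begin{equation}\label{balance}
\int_{\Omega_h}(\Delta u-\gamma(u))u_y=\frac12\int_\R|\nabla u(x,2L)|^2\dd x-\frac12\int_\R|\nabla u(x,h(x))|^2\dd x .
\end{equation}

\subsection{The ground state and its reflections}
Write $N(t)=\gamma(t)-t$ and $c_U=\lambda\sqrt{2/\pi}$, and let $I_0,K_0$ be the modified Bessel functions. Under (C), fix a complex neighborhood $\mathcal N$ of the closure of the range of $U$ on which $\gamma$ is holomorphic.

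\begin{lemma}\label{L:U}
For $j\le k+2$ we have $\partial_r^j(U-c_UK_0)=O(e^{-2\re r})$ as $r\to\infty$. Under {\rm(C)}, for some $\theta_0>0$ the function $U(r)$ extends holomorphically to $\Sigma=\{|r|<\theta_0\}\cup\{|\arg r|<\theta_0\}$. The extension is even near $0$, takes values in a compact subset of $\mathcal N$, and obeys the same estimate in $\Sigma$.
\end{lemma}

\begin{proof}
By \eqref{decay} and variation of constants,
\[
U(r)=c_UK_0(r)+\int_r^\infty\big(K_0(r)I_0(t)-I_0(r)K_0(t)\big)N(U(t))\,t\dd t .
\]
This gives the estimate for $j\le1$, and the radial equation gives the rest. Under (C), integrate along horizontal rays. For large $r_0$, the right side is then a contraction on a ball of holomorphic functions of size $O(e^{-\re r})$ in $\{\re r>r_0,\ |\arg r|<\pi/4\}$. Finally, $U$ is real analytic on $\R^2$, which takes care of bounded $r$.
\end{proof}

For a spike at depth $d$, let $U_d(x,y)=U(x,y-d)$ and
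\[
u_0=U_d-U_{-d}-U_{4L-d},\qquad E=\gamma(u_0)-\Delta u_0=N(u_0)-N(U_d)+N(U_{-d})+N(U_{4L-d}).
\]
Thus $u_0$ is $\Psi_0$ with $\tau=1-\delta d$. Let $r_1,r_2,r_3$ be the distances to the three centers. Since $N(0)=N'(0)=0$, we have within a bounded distance of $S$
\begin{equation}\label{E}
|\partial^jE|\lesssim e^{-r_1}(e^{-r_2}+e^{-r_3}),\qquad j\le k-1.
\end{equation}
In $|y|<3$ this also holds for $j=k$, by estimating the four terms separately. The leading-order surface velocity is
\begin{equation}\label{q0}
q_0(x):=2\partial_yU_d(x,0)=-2d\,U'(r)/r=2\lambda d\,r^{-3/2}e^{-r}(1+o(1)),\qquad r=\sqrt{x^2+d^2}.
\end{equation}

\subsection{A linear estimate}
Fix an even cutoff $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\chi=1$ on $[-\frac12,\frac12]$.

\begin{lemma}\label{L:lin}
There is $r_0$ such that, for every open set $\mathcal O\supset\{|y|<r_0\}$, every $w\in H^1_0(\mathcal O)$, and every $c\in\R^2$,
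\[
\|w\|_{H^1}+|c|\lesssim\|\Delta w-\gamma'(U)w-\chi(y)\,c\cdot\nabla U\|_{H^{-1}(\mathcal O)}+\Big|\int w\,\chi(y)\nabla U\Big|,
\]
with a constant independent of $\mathcal O$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $r_0\to\infty$ along which the left side is $1$ and the right side tends to $0$. A weak limit satisfies $\Delta w-\gamma'(U)w=\chi\,c\cdot\nabla U$ in $\R^2$. Testing with $c\cdot\nabla U$ gives $c=0$. Then (B) and the orthogonality give $w=0$. Hence $(\gamma'(U)-1)w_n\to0$ in $L^2$, and testing the equation of $w_n$ with $w_n$ gives $\|w_n\|_{H^1}\to0$. This is a contradiction.
\end{proof}

\section{Estimates for the Dirichlet problem}\label{S3}

In this section and the next, $s=k+\frac12$ and all functions are even in $x$. We treat two settings at once. In the \emph{real setting} only (A) and (B) are assumed, and everything is real. In the \emph{complex setting} (C) is assumed, $h$ and $d$ may be complex, and each Sobolev norm of $w$ is replaced by that of $\cosh(\rho D)w$, where $0\le\rho\le\rho_0$. We write $\|\cdot\|_{j,\rho}$ when $\rho$ matters. This norm is uniformly equivalent to the supremum of the norms of $w(\cdot+it)$ over $|t|\le\rho$, so the usual product, trace, and composition estimates hold uniformly in $\rho$.

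Flatten the domain by $\Theta_h(x,y)=(x,\,y+\chi(y)e^{-y\langle D\rangle}h)$, and let $\Delta_h$ be the pulled-back Laplacian. Put $\Xi=\chi(y-L)\partial_yU_L$. We solve $\Delta u-\gamma(u)=c\,\Xi$ with $u=0$ on $\partial\Omega_h$. For $R=(u-u_0)\circ\Theta_h$ we impose
\begin{equation}\label{Req}
\begin{gathered}
\Delta_hR=\gamma(u_0\circ\Theta_h+R)-\gamma(u_0\circ\Theta_h)+E\circ\Theta_h+c\,\Xi\quad\text{in }S,\\
R=-u_0\circ\Theta_h\ \text{ on }\partial S,\qquad\int_SR\,\Xi=0 .
\end{gathered}
\end{equation}
Define
\[
q(h,d)=\sqrt{1+h'^2}\,u_y(\cdot,h),\qquad\B(h,d)=\tfrac12q(h,d)^2,\qquad J(h,d)=\int_\R\big(\tfrac12u_y(\cdot,2L)^2-\B(h,d)\big)\dd x .
\]
For real data, $\B$ is the right side of \eqref{bern} and $J$ is the right side of \eqref{balance}.

\begin{proposition}\label{P:dir}
There is $\rho_0\in(0,1)$ such that, in either setting, for $|d-L|\le\rho_0$ and $\|h\|_s\le e^{-L/2}$ problem \eqref{Req} has a unique solution $(R,c)$ with $\|R\|_{H^{k+1}}\le e^{-L}$. It depends continuously on $(h,d)$, and holomorphically in the complex setting. Moreover,
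\begin{gather}
\|R\|_{H^{k+1}}\preceq e^{-2L}+e^{-L}\|h\|_s,\qquad\|q(0,d)-q_0\|_s\preceq e^{-2L},\label{Rest}\\
\big\|q(h_1,d)-q(h_2,d)-\langle D\rangle\big(q_0(h_1-h_2)\big)\big\|_{s-1}\preceq e^{-5L/4}\|h_1-h_2\|_s,\label{qlip}\\
J(h,d)=(4\sqrt\pi\lambda^2+o(1))L^{-1/2}e^{-2L}\sinh(2d-2L)+O(L^Ce^{-2L}\|h\|_s).\label{Jest}
\end{gather}
For real data, $u$ solves \eqref{dir} if and only if $J(h,d)=0$.
\end{proposition}

\begin{proof}
The map $(R,c)\mapsto(\Delta R-\gamma'(U_L)R-c\,\Xi,\ R|_{\partial S},\ \int R\,\Xi)$ on $H^{k+1}(S)\times\R$ is a compact perturbation of an isomorphism. By Lemma~\ref{L:lin} and elliptic regularity, it has an inverse bounded uniformly in $L$. Conjugation with $\cosh(\rho D)$ changes it by $O(\rho)$, so the same is true in the complex setting.

The operator $\Delta_h\colon H^{k+1}\to H^{k-1}$ is Lipschitz in $h\in H^s$. For $\|R\|_{H^{k+1}}\le e^{-L}$ and small $\rho_0$, the function $\gamma'(u_0\circ\Theta_h+R)-\gamma'(U_L)$ is small in $C^{k-1}$. By \eqref{E}, $\|E\circ\Theta_h\|_{H^{k-1}}\preceq e^{-2L}$, and the traces of $u_0$ on $\partial S$ have norm $\preceq e^{-3L}$. By Lemma~\ref{L:U}, near $y=0$ the function $u_0$ is the sum of a smooth function that is odd in $y$ and has size $\preceq e^{-L}$, and a function of size $\preceq e^{-2L}$ in $H^{k+2}$. Hence, with $\dot h=h_1-h_2$,
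\begin{equation}\label{trace}
\|u_0(\cdot,h_1)-u_0(\cdot,h_2)-q_0\dot h\|_s+\|\partial_yu_0(\cdot,h_1)-\partial_yu_0(\cdot,h_2)\|_{s-1}\preceq e^{-3L/2}\|\dot h\|_s .
\end{equation}
The contraction principle now gives $(R,c)$, its dependence on $(h,d)$, and the first bound in \eqref{Rest}.

When $h=0$, we have $\Delta R-R=N(u)-N(U_d)+N(U_{-d})+N(U_{4L-d})$ in $0<y<2$. Each term has $H^k$ norm $\preceq e^{-2L}$ there. So $R$ has $H^{k+2}$ norm $\preceq e^{-2L}$ in $0<y<1$, which gives the second bound.

Let $R_1,R_2$ correspond to $h_1,h_2$, and put $R^\sharp=-\chi(2y/L)e^{-y\langle D\rangle}(q_0\dot h)$. This function is orthogonal to $\Xi$ and has norm $\preceq e^{-L}\|\dot h\|_s$. Subtract the equations for $R_1$ and $R_2$. Then $R_1-R_2-R^\sharp$ solves a small perturbation of the linear problem above, with the following data, each measured in units of $L^C\|\dot h\|_s$:
\begin{itemize}
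\item the boundary values are of size $e^{-3L/2}$, by \eqref{trace};
\item the changes of $\Delta_h$ and $\Theta_h$ contribute $e^{-3L/2}$, by \eqref{E} and \eqref{Rest};
\item $(\Delta_{h_1}-\Delta)R^\sharp$ and $(\gamma'-1)R^\sharp$ contribute $e^{-3L/2}$, because $y\le L/2$ on the support of $R^\sharp$;
\item $(\Delta-1)R^\sharp$ is supported in $y\ge L/4$ and contributes $e^{-5L/4}$.
\end{itemize}
Since $\partial_yR^\sharp=\langle D\rangle(q_0\dot h)$ at $y=0$, this and \eqref{trace} prove \eqref{qlip}. We also obtain $|J(h,d)-J(0,d)|\preceq e^{-2L}\|h\|_s$.

For $h=0$ and $d=L$, uniqueness makes $u$ symmetric about $y=L$, so $J(0,L)=0$. Differentiating \eqref{Req} in $d$ at $h=0$ gives $\|\partial_dR\|_{H^2}\preceq e^{-2L}$. With $I(d)=\frac12\int q_0^2$, it follows that
\[
J(0,d)=I(2L-d)-I(d)+O(L^Ce^{-3L}|d-L|).
\]
Laplace's method gives $I'(d)=-(4\sqrt\pi\lambda^2+o(1))L^{-1/2}e^{-2d}$, and \eqref{Jest} follows. Finally, \eqref{balance} reads $c\int\Xi u_y=J$, and $\int\Xi u_y\gtrsim1$.
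\end{proof}

\begin{corollary}\label{C:lip}
In the real setting, with $q_*=2|\lambda|L^{-1/2}e^{-d}$,
\[
\|\B(h_1,d)-\B(h_2,d)\|_{s-1}\le(1+o(1))\,q_*^2\,\|h_1-h_2\|_s .
\]
\end{corollary}

\begin{proof}
By \eqref{q0} and Lemma~\ref{L:U}, $\sup|q_0|=(1+o(1))q_*$, while $\sup|q_0^{(j)}|=o(q_*)$ for $1\le j\le k+1$. By the Leibniz rule and interpolation, multiplication by $q_0$ has norm at most $(1+o(1))q_*$ on $H^s$ and on $H^{s-1}$. Now factor the difference of squares and use \eqref{Rest} and \eqref{qlip}.
\end{proof}

\section{Spectral properties}\label{S4}

Assume (C), and let $\sigma_1=4\delta\alpha_*^2\eqsim Le^{-4L}$. For $\sigma\le\sigma_1$ we construct a very accurate approximate solution and show that the linearization there is usually invertible.

We first eliminate $d$. By \eqref{Jest} and Rouch\'e's theorem, $J(h,\cdot)$ has exactly one zero $d(h)$ in $|d-L|<\rho_0$. It is holomorphic in $h$, real for real $h$, and $|d(h)-L|\preceq\|h\|_s$. Write $q(h)=q(h,d(h))$ and $\B(h)=\frac12q(h)^2$. It remains to solve
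\[
F(h):=Gh-\sigma\K(h)-\B(h)=0 .
\]
Proposition~\ref{P:dir} and Cauchy's estimate in $d$ give $\|q(h)-q(0)\|_{s-1,\rho}\preceq e^{-L}\|h\|_{s,\rho}$. So for $\|h\|_{s,\rho}\le\frac12e^{-L/2}$, and with the norms $\|\cdot\|_{s,\rho}$ and $\|\cdot\|_{s-1,\rho}$ on source and target,
\begin{equation}\label{DB}
\|\mathrm Dq(h)\|\preceq e^{-L},\qquad\|\mathrm D\B(h)\|\preceq e^{-2L},\qquad\|\mathrm D^2\B(h)\|\preceq e^{-3L/2}.
\end{equation}
For real $h$, Hadamard's formula shows that $\B(h)$ is the $L^2$ gradient of $h\mapsto\int_{\Omega_h}(\frac12|\nabla u|^2+\int_0^u\gamma)$. Hence $\mathrm D\B(h)$ and $\mathrm D^2\B(h)[\dot h,\cdot]$ are symmetric. By duality and interpolation, their bounds in \eqref{DB} also hold from $H^j$ to $H^{j-1}$ for $1\le j\le s$.

\begin{lemma}\label{L:app}
Let $n=\lfloor L^{-C_1}e^{2L}\rfloor$ with $C_1$ large. There is a real function $\bar h$, analytic in $\sigma\in[0,\sigma_1]$, such that
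\[
\|\bar h\|_s\preceq e^{-2L},\qquad\|\partial_\sigma\bar h\|_s\preceq e^{2L},\qquad\|F(\bar h)\|_s\le e^{-n}.
\]
\end{lemma}

\begin{proof}
For complex $|\sigma|<2\sigma_1$, set $h_0=0$ and $h_{j+1}=G^{-1}(\B(h_j)+\sigma\K(h_j))$. Let $\rho_j=\rho_0(1-\frac{j-1}n)$ for $1\le j\le n+1$. By \eqref{Rest}, $\|h_1\|_{s,\rho_1}\preceq e^{-2L}$. In passing from $\rho_j$ to $\rho_{j+1}$, each derivative costs a factor $O(n)$. Hence, as long as the iterates have norm at most $2\|h_1\|_{s,\rho_1}$,
\[
\|h_{j+1}-h_j\|_{s,\rho_{j+1}}\le L^C(ne^{-2L}+n^2e^{-4L})\|h_j-h_{j-1}\|_{s,\rho_j}.
\]
For large $C_1$ the factor is at most $1/e$, and the induction closes. Take $\bar h=h_n$, so that $F(\bar h)=G(h_n-h_{n+1})$. The bound on $\partial_\sigma\bar h$ is Cauchy's estimate.
\end{proof}

The linearization at $\bar h$ is
\[
\Ls=G-\sigma\,\partial_x\,a\,\partial_x-\mathrm D\B(\bar h),\qquad a=(1+\bar h'^2)^{-3/2}.
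\]
For $\sigma>0$ it is self-adjoint on the even functions in $L^2$, with domain $H^2$.

\begin{proposition}\label{P:gap}
There is $c_1>0$ such that, for all $\sigma\in[0,\sigma_1]$ outside a set of measure $2e^{-c_1n}$, the operator $\Ls\colon H^s\to H^{s-2}$ has an inverse of norm at most $e^{n/4}$.
\end{proposition}

\begin{proof}
By \eqref{DB}, $\langle\Ls\varphi,\varphi\rangle\ge\frac\sigma4\|\varphi'\|_0^2-\sigma^{-1}\|\varphi\|_0^2$, and
\begin{equation}\label{ell}
\|\varphi\|_{j+2}\lesssim\sigma^{-1}\big(\|\Ls\varphi\|_j+\|\varphi\|_{j+1}\big),\qquad0\le j\le s-2.
\end{equation}
Let $\Pi$ be the spectral projection of $\Ls$ on $(-\infty,G/2]$. These two bounds show that $\Pi\colon L^2\to H^s$ has norm at most $\sigma^{-C}$. Thus $\mathrm D\B(\bar h)\Pi=q(\bar h)\,\mathrm Dq(\bar h)\Pi$ is a bounded map $L^2\to L^\infty$ followed by multiplication by an $L^2$ function. Its Hilbert--Schmidt norm is therefore at most $\sigma^{-C}$. Every unit vector $\varphi$ in the range of $\Pi$ satisfies
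\begin{equation}\label{low}
G/2\le\langle\mathrm D\B(\bar h)\varphi,\varphi\rangle\preceq e^{-2L}\|\varphi\|_1 .
\end{equation}
The first inequality bounds the rank of $\Pi$ by $4G^{-2}$ times the square of the Hilbert--Schmidt norm. So, after enlarging $C$, the spectrum below $G/2$ consists of at most $\sigma^{-C}$ eigenvalues.

The second inequality in \eqref{low} gives $\|\varphi'\|_0\ge L^{-C}e^{2L}$. By \eqref{DB} and Lemma~\ref{L:app},
\[
\langle(\partial_\sigma\Ls)\varphi,\varphi\rangle=\int(a+\sigma\partial_\sigma a)\varphi'^2-\langle\mathrm D^2\B(\bar h)[\partial_\sigma\bar h,\varphi],\varphi\rangle\ge\tfrac12\|\varphi'\|_0^2-L^Ce^{L/2}\|\varphi\|_1\ge1 .
\]
By analytic perturbation theory \cite[Chapter~VII]{Ka}, the $j$th eigenvalue thus increases with $\sigma$ at rate at least $1$ while it is below $G/2$. It lies in $(-e^{-n/8},e^{-n/8})$ only on an interval of length at most $2e^{-n/8}$. Discard $[0,e^{-c_1n}]$ and these intervals, of which at most $e^{Cc_1n}$ remain. For small $c_1$ the total length is at most $2e^{-c_1n}$. For the other $\sigma$, \eqref{ell} bounds the inverse by $\sigma^{-C}e^{n/8}\le e^{n/4}$.
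\end{proof}

\section{A priori estimates for vortex spikes}\label{S5}

In this section and the next, $(u,h)$ is an arbitrary vortex spike with $0\le\sigma\le e^{-L}$. We identify $(x,y)$ with $z=x+iy$ and fix $\beta=1/20$. By \eqref{spike},
\[
|h|\le L/4,\qquad|h'|\le1,\qquad\|h''\|_0\le L^{-1/2}.
\]
So the surface is uniformly $C^{1,1/2}$, and the local $C^{1,\beta}$ estimates of \cite[Section~8.11]{GT} hold with uniform constants.

\begin{lemma}\label{L:real}
Let $\eps_0$ be small. After a horizontal translation, there is $d=L+O(\log L)$ such that $|u|+|\nabla u|\lesssim e^{-|z-id|}$ and
\[
0\le h\preceq e^{-2\max(L,|x|)},\qquad\|h\|_{C^{1,\beta}}\preceq e^{-0.6L},\qquad\|u-u_0\|_{C^1(\overline{\Omega}_h)}\preceq e^{-1.6L}.
\]
\end{lemma}

\begin{proof}
The matrix $\int\chi(y)\nabla U\otimes\nabla U$ is invertible. By Brouwer's theorem, we can therefore move the center by $O(\eps_0)$ and then translate horizontally so that $\int(u-U_d)\chi(y-d)\nabla U_d=0$ and $|u-U_d|\lesssim\eps_0$. Put $d_*=\min(d,2L-d)\ge L/2-1$ and $r_1=|z-id|$.

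Outside a fixed disk, $\gamma(u)/u\ge\frac12$, so $|u|\lesssim e^{-r_1/2}$ by the maximum principle. Then $\gamma(u)/u\ge1-1/r_1$ outside a larger disk. Since $\Delta e^{-r_1}=(1-1/r_1)e^{-r_1}$, we get $|u|\lesssim e^{-r_1}$, and the same bound for $\nabla u$ follows.

Now apply the maximum principle to \eqref{bern}. It gives $0\le 2Gh\le\sup|\nabla u(\cdot,h)|^2$. The surface is at distance at least $L/4-1$ from the center, so first $h\le1$ and then $h\preceq e^{-2d}$. Comparison with multiples of $e^{\pm2x}$ gives $h\preceq e^{-2|x|}$, because $8\sigma\le G$. Interpolation with $C^{1,1/2}$ gives $\|h\|_{C^{1,\beta}}\preceq e^{-0.6d}$.

Since $U_d-U_{-d}$ vanishes at $y=0$, the boundary values of $R=u-u_0$ have $H^1$ and $C^{1,\beta}$ norms $\preceq e^{-1.6d_*}$. Also,
\[
|\Delta R-\gamma'(U_d)R|\lesssim\eps_0|R|+|E| ,\qquad\Big|\int R\,\chi(y-d)\nabla U_d\Big|+\|E\|_{L^2\cap L^\infty}\preceq e^{-2d_*}.
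\]
Subtract an extension of the boundary values and apply Lemma~\ref{L:lin}. For small $\eps_0$ this gives $\|R\|_{H^1}\preceq e^{-1.6d_*}$, and local estimates give the same bound in $C^1$.

Finally, the two boundary integrals in \eqref{balance} are equal. The one over the nearer boundary is at least $L^{-C}e^{-2d_*}$, and the other is $\preceq e^{-2(2L-d_*)}$. Hence $d_*=L+O(\log L)$.
\end{proof}

Let $Z\colon S\to\Omega_h$ be the conformal map that preserves both ends and has $\re Z(0)=0$. The bounded harmonic function $\im Z^{-1}(z)-\im z$ has boundary values $-h$ and $0$. The $C^{1,\beta}$ estimate and Cauchy's estimate give
\begin{equation}\label{Z}
\|Z'-1\|_{C^\beta(\overline S)}\le e^{-L/2},\qquad|Z(\zeta)-\zeta|\le e^{-L/2}(1+|\zeta|),\qquad|Z''(x+iy)|\lesssim y^{\beta-1}\quad(y\le d).
\end{equation}
The harmonic function $\arg Z'$ has boundary values $\arctan h'(\re Z)$ and $0$. So the boundary values of $Z''/Z'$ have $L^2$ norm $\lesssim\|h'\|_1=o(1)$. By the Hardy--Littlewood maximal theorem,
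\begin{equation}\label{M}
M(x):=\sup_{0<y<2L}|Z''(x+iy)|\quad\text{satisfies}\quad\|M\|_0=o(1).
\end{equation}
The function $\Phi=u\circ Z$ solves $\Delta\Phi=|Z'|^2\gamma(\Phi)$ and vanishes on $\partial S$, so it is bounded in $C^{2,\beta}(\overline S)$. We need its shape near every point of the surface, however distant. Put
\[
\mu(x)=x/\sqrt{x^2+d^2},\qquad\nu(x)=\sqrt{1-\mu(x)^2}.
\]

\begin{lemma}\label{L:shape}
There is a real function $P$ with $\log|P(x)|=-(1+o(1))\sqrt{x^2+L^2}$ such that, uniformly in $x\in\R$,
\[
\frac{\Phi(x+\xi,y)}{P(x)}=e^{-\mu(x)\xi}\,\frac{\sinh(\nu(x)y)}{\nu(x)}+o(1)\qquad\text{in }C^2\big([-1,1]_\xi\times[0,1]_y\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ be $2\pi c_U$ times the Dirichlet Green function of $1-\Delta$ in $S$ with pole at $id$. Put $\nu_1=(1+\pi^2/4L^2)^{1/2}$. By the method of images and Lemmas~\ref{L:U} and~\ref{L:real}, $|u-\mathcal G|\preceq e^{-1.6L}$ where $|z-id|\ge d-3$.

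In $x>d$ we have $|(1-\Delta)(u-\mathcal G)|\lesssim e^{-2x}$, and $|u-\mathcal G|\preceq e^{-2x}$ on $\partial\Omega_h$. Choose $\omega\in[\frac12,1]\cap\frac\pi L\mathbb Z$, put $\nu_2=\sqrt{1+\omega^2}$, and consider
\[
W=8Le^{-\nu_1(x-d)}\sin\tfrac{\pi y}{2L}+e^{-\nu_2(x-d)}(2\cos\omega y-1).
\]
Then $(1-\Delta)W=\omega^2e^{-\nu_2(x-d)}$, and $W\ge\frac12e^{-\nu_2(x-d)}$ on the boundary of $\Omega_h\cap\{x>d\}$. Using $W$ as a barrier, and arguing in the same way for $x<-d$, we find
\begin{equation}\label{uG}
|u-\mathcal G|\preceq e^{-1.6L-\nu_1(|x|-d)_+}\le e^{-0.1L-\nu_1r}\qquad\text{for }y\le3,\quad r=\sqrt{x^2+d^2}.
\end{equation}
Here we used $r\le\sqrt2\,d+(|x|-d)_+$.

Let $m(t)$ be the derivative at $y=0$ of the Dirichlet heat kernel of $(0,2L)$ with source at $d$. Then
\begin{gather*}
P_0(x):=\mathcal G_y(x,0)=\sqrt\pi\,c_U\int_0^\infty t^{-1/2}e^{-t-x^2/4t}m(t)\dd t,\\
m(t)\eqsim(Lt^{-3/2}+L^{-2})\,e^{-d^2/4t-\pi^2t/4L^2}.
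\end{gather*}
The estimate follows from the image series for $t\ll L^2$, the eigenfunction series for $t\gg L^2$, and positivity and scaling in between. The exponent in the integrand is thus $-\nu_1^2t-r^2/4t$. By Laplace's method, $|P_0(x)|\eqsim(Lr^{-3/2}+L^{-2})e^{-\nu_1r}$. Moreover, for bounded $\xi$ the integrals for $P_0(x)$ and $P_0(x+\xi)$ both concentrate at $t=(\frac12+o(1))r$. Hence $P_0(x+\xi)/P_0(x)=e^{-\mu(x)\xi}+o(1)$.

By the boundary Harnack inequality, the positive functions $\mathcal G(x+\cdot,\cdot)/P_0(x)$ are locally bounded. Any limit with $L\to\infty$ and $\mu(x)\to\mu$ solves $\Delta w=w$ in the half-plane, with Cauchy data $(0,e^{-\mu\xi})$. It therefore equals $e^{-\mu\xi}\sinh(\nu y)/\nu$, read as $e^{-\mu\xi}y$ when $\nu=0$. By \eqref{Z} and \eqref{uG}, the same limit is obtained for $\Phi$ with $P(x)=P_0(\re Z(x))$. Schauder estimates give convergence in $C^2$.
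\end{proof}

\section{Continuation into the complex plane}\label{S6}

We now assume (C) and $\sigma\le\exp(-e^{(2+\eps)L})$. Fix $\eps_1\in(0,\frac1{20}]$ with $2\sqrt{1+4\eps_1^2}<2+\eps/2$, and set
\[
x_0=\eps_1L,\qquad\mu_0=\mu(x_0)\ge\eps_1/2,\qquad X_\infty=e^{(2+\eps/2)L}.
\]
Only $|x|\le X_\infty$ will be considered. A quantity is \emph{negligible} if it is $O(\exp(-L^jX_\infty))$ for every fixed $j$. Thus $\sigma$ is negligible, and negligible quantities remain so after division by powers of $P(x)$. We also fix $c_0\in(0,\frac1{100})$, small compared with $\eps_1$.

\subsection{The characteristic system}
Formally, regard $z$ and $w=\bar z$ as independent, so that $4u_{zw}=\gamma(u)$. On the surface, $u_z\dd z+u_w\dd w=0$ and $Y:=-i(z-w)=2h$. For $\sigma=0$, the Bernoulli condition $4u_zu_w=GY$ then says that $\mathrm dw/\mathrm dz=-4u_z^2/(GY)$. We use these relations as a definition, also when $\sigma>0$.

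Fix $x$ and $T<d$, and let $Q_T=\{(a,b):|b|\le a\le T\}$. Put $z(a)=Z(x+ia)$, and $w(b)=\overline{z(b)}$ for $b\ge0$. We seek functions $\psi,p$ on $Q_T$, and a continuous extension of $w$ to $[-T,0]$, such that
\begin{subequations}\label{V}
\begin{align}
\psi(a,b)&=\psi(|b|,b)+\int_{|b|}^ap(a',b)z'(a')\dd a',\label{Va}\\
p(a,b)&=u_z(z(a))-\frac14\int_b^a\gamma(\psi(a,b'))w'(b')\dd b',\label{Vb}\\
w'(-t)&=-z'(t)f/Y\qquad(0<t\le T).\label{Vc}
\end{align}
\end{subequations}
Here $\psi(t,t)=u(z(t))$, $\psi(t,-t)=0$, and
\[
Y=-i\big(z(t)-w(-t)\big),\qquad f=-4G^{-1}p(t,-t)^2 .
\]
We view $Y$ and $f$ as functions of $\zeta=x+it$. Then
\begin{equation}\label{Yt}
Y_t=Z'(\zeta)\,(1-f/Y).
\end{equation}
On the real axis,
\begin{equation}\label{axis}
Y=2\im Z,\qquad f=\frac{\Phi_y^2}{GZ'^2}=|f|\,\frac{\overline{Z'}}{Z'},\qquad Y-|f|\text{ is negligible}.
\end{equation}
Indeed, by \eqref{bern} the function $2Gh-|\nabla u(\cdot,h)|^2$ has $L^2$ norm at most $\sigma$. It is bounded in $C^\beta$, and hence is $O(\sigma^\beta)$. By Lemma~\ref{L:shape}, it follows that $Y/f=1+o(1)$ on the real axis.

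Take $\psi\in C(Q_T)$ and $w'\in L^1(-T,0)$ as the unknowns, with $p$ given by \eqref{Vb}. If two nearby pairs differ by $m(a)$ in $C(Q_a)\times L^1(-a,0)$, then the right sides of \eqref{Va} and \eqref{Vc} differ there by $O(\int_0^am)$, with a constant that may depend on $L$ and $x$. So \eqref{V} is a Volterra system. It has a unique local solution, which continues while $\psi$ stays in a compact subset of $\mathcal N$ and $w'$ and $1/Y$ stay bounded.

By \eqref{Z}, the data $z'$ and $u_z\circ z=(\Phi_x-i\Phi_y)/2Z'$ are continuous. Their first derivatives are continuous for $a>0$ and have the integrable bound $O(1+a^{\beta-1})$. By the implicit function theorem, a solution on $Q_T$ persists for nearby $x$ and is $C^1$ in $x$. Differentiating \eqref{V} shows that $\psi,p,w,w'$ are $C^1$ in $(x,a,b)$ for $b\ne0$, that $p_a,p_x,w_x$ are continuous across $b=0$ for $a>0$, and that $Y,f$ are $C^1$ for $t>0$. In particular,
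\begin{equation}\label{pa}
p_a=\frac{\mathrm d}{\mathrm da}u_z(z(a))-\frac14\gamma(\psi(a,a))w'(a)-\frac14z'(a)\int_b^a\gamma'(\psi)\,p\,w'\dd b'.
\end{equation}

Call $x+iT$ \emph{admissible} if the solution exists on $Q_T$ and $|Y/f-1|\le c_0$ for $0\le t\le T$. Then $|z'|,|w'|\le1.02$. Real points are admissible.

\subsection{Estimates at admissible points}
We determine $f$, first far from the spike and then near it.

\begin{lemma}\label{L:far}
At admissible points with $t\le\frac12$,
\[
f=G^{-1}P(x)^2\big(e^{-2i\mu(x)t}+o(1)\big),\qquad f_t/f=-2i\mu(x)+o(1)+O(M(x)).
\]
\end{lemma}

\begin{proof}
Lemma~\ref{L:shape} and Gronwall's inequality give $|\psi|+|p|+|\psi_b|+|p_b|\lesssim|P|$. So $Y=o(1)$, and hence $w(b)=w(0)-ib+o(1)$. After an integration by parts, we may replace $w'$ by $-i$ in \eqref{Vb} and \eqref{pa} at a cost $o(P)$. Thus, up to $o(1)$, the pair $(\psi,p)/P$ solves the linear system \eqref{Va}--\eqref{Vb} with $\gamma(\psi)=\psi$, $z'=i$, $w'=-i$, and the data of Lemma~\ref{L:shape}. The solution of that system is
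\[
\psi^0=e^{-i\mu(a-b)/2}\,\nu^{-1}\sinh\big(\nu(a+b)/2\big),\qquad p^0=-i\psi^0_a,\qquad p^0(t,-t)=-\tfrac i2e^{-i\mu t}.
\]
Hence $(\psi,p)/P=(\psi^0,p^0)+o(1)$, and \eqref{pa} gives $p_a/P=p^0_a+o(1)+O(M)$. Finally, $p_b(t,-t)=0$ because $\gamma(0)=0$, so $f_t/f=2p_a/p$ at $(t,-t)$.
\end{proof}

From now on $r=r(\zeta)=\sqrt{\zeta^2+d^2}$. For $x\ge0$ and $0\le t<d$, the derivative $\zeta/r$ lies in the closed first quadrant. Therefore $\im r$ increases with $x$ and $t$, and
\begin{equation}\label{r}
\hat r(t):=\sqrt{d^2-t^2}\le\re r\le\sqrt{x^2+d^2},\qquad\im r=xt/\re r\ge\mu(x)t .
\end{equation}
Extend $q_0$ by \eqref{q0} and let $f_0=q_0^2/G$. Define $r_*\sim3\log L$, $t_*$, and $\kappa_*$ by
\[
8\lambda^2d^3G^{-1}r_*^{-4}e^{-2r_*}=1,\qquad t_*=\sqrt{d^2-r_*^2},\qquad\kappa_*=2d/r_* .
\]
On the set
\[
\mathcal H=\{x+it:|x|\le2x_0,\ 0\le t\le t_*,\ |\im r|\le3\pi/8\},
\]
Lemma~\ref{L:U} gives
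\begin{equation}\label{f0}
\arg f_0=-2\im r+o(1),\qquad\kappa_*|f_0|+|f_0'|\lesssim e^{-2(\hat r(t)-r_*)},\qquad L/|f_0|=o(X_\infty).
\end{equation}
In the variable $\xi$ defined by $\zeta=it_*+i\xi/\kappa_*$, we have locally uniformly
\begin{equation}\label{inner}
r=r_*-\xi/2+o(1),\qquad\kappa_*f_0=e^\xi+o(1).
\end{equation}

\begin{lemma}\label{L:near}
If $x+iT\in\mathcal H$ is admissible, then $f=(1+o(1))f_0$ there. On $Q_T$, the function $\psi$ takes values in a fixed compact subset of $\mathcal N$, and $|p|\lesssim L$.
\end{lemma}

\begin{proof}
We compare $\psi$ with the complexification of $U_d-U_{-d}$, namely
\[
\mathcal U(z,w)=U(r_1)-U(r_2),\qquad r_1^2=(z-id)(w+id),\quad r_2^2=(z+id)(w-id).
\]
Put $R_0=\psi-\mathcal U$ and $R_1=2(p-\mathcal U_z)$, with $\mathcal U$ evaluated at $(z(a),w(b))$. By continuity in $T$, we may assume that $|f|\le2|f_0|$ on the segment and $|R_0|\le1/r_*$ on $Q_T$, provided that we improve both bounds. They hold for $T=0$ by Lemma~\ref{L:real}.

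\emph{The location of $r_1$ and $r_2$.} If $z=x+ia$ and $w=x-ib$, then
\[
r_1^2=(d-a+ix)(d-b-ix),\qquad r_2^2=(d+a-ix)(d+b+ix).
\]
In this case $|\arg r_j|\le|\arg r(x+iT)|=o(1)$, and $\re r_j\ge\hat r_j$, where
\[
\hat r_1=\sqrt{(d-a)(d-b)},\qquad\hat r_2=\sqrt{(d+a)(d+b)}\ge\max(\hat r_1,r_*).
\]
Each of the four factors has modulus between $r_*^2/2d$ and $3L$. By \eqref{Z} and \eqref{f0}, the true $z(a)$ and $w(b)$ differ from the values above by $O(1/\kappa_*)$. This changes $r_j$ by $O(1)$ and its argument by $O(1/r_*)$. Hence $r_j\in\Sigma$ and $|U(r_j)|\lesssim e^{-\hat r_j}$.

\emph{The error equations.} Since $4\mathcal U_{zw}=\gamma(U(r_1))-\gamma(U(r_2))$, we have
\[
2\partial_aR_0=z'R_1,\qquad2|\partial_bR_1|\le|w'|\big(\Gamma|R_0|+Ce^{-\hat r_1-\hat r_2}\big),
\]
where $\Gamma\le C$ is the supremum of $|\gamma'|$ between $\mathcal U$ and $\psi$. Use $t=(a-b)/2$ as time. For $t\ge d/r_*$ we have $\hat r_1^2\ge2t(d-t_*)\ge r_*$, and therefore $\Gamma\le1.02$.

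On $b=a$, Lemma~\ref{L:real} gives $|R_0|+|R_1|\preceq e^{-1.6L}$. On $b=-a$ we use $\mathcal U(z,z)=0$ and \eqref{f0} to get
\[
|R_0|\lesssim|Y|\,\kappa_*e^{-\hat r(t)}\lesssim e^{r_*-2\hat r(t)}=e^{r_*-\hat r_1-\hat r_2}.
\]
Let $\Lambda$ be the piecewise linear function with $\Lambda(0)=0$ whose slope is a large constant for $t<d/r_*$ and $1.1$ afterwards. It is concave, and $\Lambda(t)=1.1t+o(L)$. On the slice $a-b=2t$ of $Q_T$, let $m(t)$ be the maximum of $\max(|R_0|,|R_1|)$, and let $m_0(t)$ be the maximum of $L^Ce^{-1.6L}+e^{r_*-\hat r_1-\hat r_2}$. Integration along the characteristics gives
\[
m(t)\le C\sup_{[0,t]}m_0+\int_0^t\big(0.95\,\Lambda'm+Cm_0\big),\qquad\text{whence}\qquad\sup e^{-\Lambda}m\lesssim\sup e^{-\Lambda}m_0 .
\]
The function $\Lambda(\frac{a-b}2)+\hat r_1+\hat r_2$ is concave on the triangle $Q_T$. At the vertices it equals $2d$, $2d$, and $\Lambda(T)+2\hat r(T)$. Therefore
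\begin{equation}\label{Rbound}
|R_0|+|R_1|\lesssim e^{1.1T-1.6L+o(L)}+e^{r_*-2\hat r(T)}\qquad\text{on }Q_T .
\end{equation}

\emph{Conclusion.} The right side of \eqref{Rbound} is $o(1/r_*)$. This improves the bound on $R_0$ and proves the assertions about $\psi$ and $p$. We claim that it is also small compared with $|q_0|\eqsim L|r|^{-3/2}e^{-\re r}$ at $x+iT$. We have
\[
T^2+(\re r)^2=d^2+x^2+(\im r)^2\le1.011L^2,
\]
so $1.1T+\re r\le1.5L$. This handles the first term. If $T\le d/2$, then $2\hat r(T)\ge1.7L$, which handles the second. If $T\ge d/2$, then $|x|\lesssim1$ by \eqref{r}, so $r=\hat r(T)+O(1)$. The second term divided by $|q_0|$ is then $\lesssim L^{-1}\hat r^{3/2}e^{r_*-\hat r}\le L^{-1}r_*^{3/2}$. The claim follows.

Finally, $\mathcal U_z(z,z)=-\frac i2q_0(z)$. At $z=z(T)$, replacing the second argument by $z-iY$ changes this by $O(|Yq_0|)$, in view of the formula for $\mathcal U_{zw}$. Hence $p(T,-T)=-\frac i2(1+o(1))q_0(x+iT)$, that is, $f=(1+o(1))f_0$.
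\end{proof}

The next lemma says that $Y$ and $f$ are holomorphic up to a negligible error.

\begin{lemma}\label{L:CR}
Let $x+iT$ be admissible, with $T\le\frac12$ or $x+iT\in\mathcal H$, and suppose that $\int_0^T|f|^{-1}\dd t\lesssim X_\infty$. Then $(\partial_t-i\partial_x)Y$ and $(\partial_t-i\partial_x)f$ are negligible for $0<t\le T$.
\end{lemma}

\begin{proof}
Let a dot denote $\partial_a-\partial_b-i\partial_x$. Then $\dot z=0$, and $\dot w=0$ for $b>0$. We have $\dot\psi=0$ on $b=-a$, where $\psi$ vanishes. On $b=a$,
\begin{align*}
\dot\psi&=2pz'-(\partial_y+i\partial_x)\Phi=0,\\
\dot p&=(\partial_y-i\partial_x)(u_z\circ Z)-\tfrac12\gamma(u)w'=-\tfrac i2\overline{Z'}\,(\Delta u-\gamma(u))=0 .
\end{align*}
For $b\ne0$, differentiation of \eqref{V} gives
\[
\partial_a\dot\psi=\dot pz',\qquad\partial_b\big(\dot p-\tfrac14\gamma(\psi)\dot w\big)=\tfrac14\gamma'(\psi)(\dot\psi w'-\psi_b\dot w),\qquad\partial_t[\dot w(-t)]=\frac{z'f}Y\Big(\frac{2\dot p}p-\frac{i\dot w}Y\Big).
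\]
The function $\dot p-\frac14\gamma(\psi)\dot w=p_a-ip_x+\frac i4\gamma(\psi)w_x$ is continuous across $b=0$. By \eqref{axis}, $\dot w(0^-)=i\overline{Z'}(|f|/Y-1)$ is negligible. The previous lemmas give $|f|\le1$ and $|p|+|\psi_b|\lesssim L$. With $m(a)=\sup_b(|\dot\psi(a,b)|+|\dot w(b)|)$, we obtain
\[
|\dot p(a,b)|\preceq m(a),\qquad m(a)\le|\dot w(0^-)|+L^C\int_0^a|f|^{-1}m\dd t .
\]
Gronwall's inequality completes the proof.
\end{proof}

\subsection{Continuation from the far field}
We first show that the wave continues to a strip of fixed width. The real axis is used up to $x=X_\infty$ in this step, which expresses the absence of ripples.

\begin{proposition}\label{P:far}
All points with $x_0\le x\le2x_0$ and $0\le t\le\frac12$ are admissible, and $Y/f=1+o(1)$ there.
\end{proposition}

\begin{proof}
At admissible points with $x\ge x_0$ and $t\le\frac12$, put
\[
v=\frac Yf-1,\qquad\kappa=\frac{Z'}f,\qquad\varrho(x,t)=x+\frac1{\mu_0}\int_0^t\re\kappa(x+it')\dd t' .
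\]
By Lemma~\ref{L:far}, $|\kappa|\ge e^L$ and $\arg\kappa=2\mu t+o(1)$. In particular $\re\kappa\ge|\kappa|/2$. Call $X\in[x_0,X_\infty]$ \emph{good} if, above each $x\in[x_0,X]$, the admissible points reach $t=\frac12$ or $\varrho=X$. We claim that for good $X$,
\begin{equation}\label{claim}
v=o(1)\quad\text{on the compact set }\{\varrho\le X\}.
\end{equation}
The value $x_0$ is good. An increasing limit of good values is good, by Lemma~\ref{L:far} and the continuation criterion. By \eqref{claim} and persistence of solutions, values slightly larger than a good one are good. So the claim implies that $X_\infty$ is good. This proves the proposition, since $|\kappa|=o(X_\infty)$ for $x\le2x_0$.

To prove \eqref{claim}, note that Lemma~\ref{L:CR} applies on $\{\varrho\le X\}$. Let $\err$ stand for any function of $x$ that is bounded by $o(1)$ plus a function with $L^2$ norm $o(1)$. Thus $\int_x^{x'}|\err|=o(1)(1+x'-x)$, and $M=\err$ by \eqref{M}.

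\emph{The real axis.} By \eqref{axis} and Lemma~\ref{L:shape}, $|f|_x=(-2\mu+\err)|f|$ there. Choose a negligible step $\ell>0$ for which $(Y-|f|)/\ell$ is still negligible. Since $Y_x=2\im Z'$ is bounded in $C^\beta$, it differs negligibly from the average of $|f|_x$ over $[x,x+\ell]$. Hence $Y_x=(-2\mu+\err)|f|$, and
\begin{equation}\label{imk}
\im\kappa(x)=\frac{|Z'|\sin(3\arg Z')}{|f|}=\big(\tfrac32+o(1)\big)\frac{Y_x}{|f|}=-3\mu+\err .
\end{equation}

\emph{The level curves.} Up to a negligible term, $\mu_0\varrho_x=\mu_0+\im\kappa(x+it)-\im\kappa(x)$. So the level curves of $\varrho$ are graphs $\zeta(x)=x+it(x)$ with
\begin{equation}\label{level}
t'=-\tan(2\mu t)+o(1),\qquad\im(\kappa\zeta')=-3\mu-\mu_0+\err .
\end{equation}
In particular $|\zeta'|\le2$, and $t'<0$ at $t=\frac12$. When followed to the right, the curve $\varrho=X'\le X$ therefore stays in $t\le\frac12$ and ends at the real point $X'$.

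\emph{The equation along a level curve.} Put $V=ve^v$. By \eqref{Yt}, up to a negligible term,
\[
V_x=-i\kappa V-(f_x/f)(1+v)^2e^v .
\]
Here $f_x/f=-2\mu+\err$ by Lemmas~\ref{L:far} and~\ref{L:CR}, and $(1+v)^2e^v=1+(3+O(c_0))V$. The function $\mu/\kappa$ is $o(1)$, and its derivative along the curve is $\err$. Hence $\widetilde V=V+2i\mu/\kappa$ satisfies
\[
\frac{\mathrm d}{\mathrm dx}\widetilde V(\zeta(x))=\zeta'\big(-i\kappa+6\mu+O(c_0\mu)\big)\widetilde V+\err .
\]
By \eqref{level}, the real part of the coefficient is $3\mu-\mu_0+O(c_0\mu)+\err\ge\mu_0+\err$. At $X'$ we have $\widetilde V=o(1)$. Integrating to the left gives
\[
|\widetilde V(\zeta(x))|\lesssim o(1)+\int_x^{X'}e^{-\mu_0(x'-x)/2}|\err(x')|\dd x'=o(1),
\]
which proves \eqref{claim}.
\end{proof}

\subsection{Continuation toward the branch point}
Let $\theta=3\pi/8$, and let $A$ be a large constant. For $|x|\le2x_0$, let $T(x)$ be the least of
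\[
T_1=t_*-\frac A{\kappa_*}+|x|\tan\frac\pi8,\qquad T_2=\theta\Big(1+\frac{d^2}{x^2+\theta^2}\Big)^{1/2},\qquad T_3=\frac12+\frac{\mu_0}2(2x_0-|x|),
\]
where $T_3$ is included only for $|x|\ge x_0$. The function $T$ is continuous and $T(2x_0)=\frac12$. The graph of $T_2$ is the curve $|\im r|=\theta$. By \eqref{inner}, it meets the graph of $T_1$ at $\kappa_*|x|=2\theta+o(1)$. Since $2\theta\tan\frac\pi8<1$, we have $T\le t_*-(A-1)/\kappa_*$. Thus
\[
\mathcal H_A:=\{x+it:|x|\le2x_0,\ 0\le t\le T(x)\}\subset\mathcal H .
\]
By \eqref{f0}, we can fix $A$ so large that $|f_0'|\le c_0^2$ on $\mathcal H_A$.

\begin{proposition}\label{P:near}
All points of $\mathcal H_A$ are admissible, and $|Y/f_0-1|\le c_0/2$ there.
\end{proposition}

\begin{proof}
By reflecting the wave in $x=0$, it is enough to treat $x\ge0$. Put $v_0=Y/f_0-1$. The assertion holds at $x=2x_0$ by Proposition~\ref{P:far} and Lemma~\ref{L:near}. Suppose that it holds for $x\ge x_1$. We show that then $|v_0|<c_0/2$ for $x\ge x_1$. By Lemma~\ref{L:near} the admissibility condition is also strict, so $x_1$ can be decreased. The assertion passes to limits by the same lemma and the continuation criterion. Hence it will hold for all $x\ge0$.

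Suppose that $|v_0|=c_0/2$ at some point. There $x<2x_0$ and $t>0$. By \eqref{Yt} and Lemmas~\ref{L:near} and~\ref{L:CR},
\[
f_0\,\partial_xv_0=-\frac{iv_0}{1+v_0}-(1+v_0)f_0'+o(1)=-iv_0\big(1+O(c_0)\big).
\]
By \eqref{f0}, the derivative of $\log|v_0|$ in the direction $e^{i\varphi}$ is therefore
\[
|f_0|^{-1}\big(\sin(\varphi+2\im r)+O(c_0)\big),\qquad0\le2\im r\le3\pi/4 .
\]
If $t<T(x)$, take $\varphi=\pi/8$. If $t=T(x)$, follow the graph of $T$ to the right. Then $\varphi+2\im r$ lies
\begin{itemize}
\item in $[\pi/8,7\pi/8]$ below the graph and along $T_1$;
\item in $[\pi/4,3\pi/4]$ along $T_2$, where $-\pi/2\le\varphi\le0$;
\item in $[\mu_0/2,3\pi/4]$ along $T_3$, where $2\im r\ge\mu_0$ by \eqref{r}.
\end{itemize}
Since $c_0\ll\mu_0$, in each case $|v_0|$ increases along a path in $\mathcal H_A\cap\{x\ge x_1\}$. This contradicts $|v_0|\le c_0/2$.
\end{proof}

\section{Proof of the main results}\label{S7}

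\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{T1}]
(a) Fix $\rho'\in(0,\rho_0]$ with $e^{2\rho'}<1+\eps$, and let $|d-L|\le\rho'$. With $A_\sigma=G-\sigma\partial_x^2$, condition \eqref{bern} reads
\begin{equation}\label{fix}
h=A_\sigma^{-1}\B(h,d)+\sigma\partial_xA_\sigma^{-1}\big(h'/\sqrt{1+h'^2}-h'\big).
\end{equation}
As operators from $H^{s-1}$ to $H^s$,
\[
\|A_\sigma^{-1}\|\le\frac1G+\frac1{2\sqrt{G\sigma}},\qquad\|\sigma\partial_xA_\sigma^{-1}\|\le1+\sqrt{\sigma/G}\preceq1 .
\]
The hypothesis on $\alpha$ says that $2\sqrt{G\sigma}\ge(1+\eps)4\lambda^2L^{-1}e^{-2L}$. By Corollary~\ref{C:lip}, on the ball $\|h\|_s\le e^{-L/2}$ the right side of \eqref{fix} has Lipschitz constant at most $e^{2\rho'}/(1+\eps)+o(1)<1$. At $h=0$ it has norm $\preceq e^{-2L}$, by \eqref{Rest}. So there is a fixed point $h_d$, continuous in $d$, with $\|h_d\|_s\preceq e^{-2L}$. By \eqref{Jest}, $J(h_d,d)$ has opposite signs at $d=L\pm\rho'$. A zero gives a solution of \eqref{dir}--\eqref{bern}.

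(b) By (a), we need only consider $\alpha\le2\alpha_*$, that is, $\sigma\le\sigma_1$. Let $\sigma$ lie outside the exceptional set of Proposition~\ref{P:gap}. Near $\bar h$, the second derivative of $F\colon H^s\to H^{s-2}$ is bounded by $1$. By Lemma~\ref{L:app}, the map $\varphi\mapsto\varphi-\Ls^{-1}F(\bar h+\varphi)$ is a contraction of the ball $\|\varphi\|_s\le e^{-n/2}$. Its fixed point gives a solution with $\|h\|_s\preceq e^{-2L}$. The exceptional values of $\alpha=\sqrt{L\sigma}$ form a set of measure at most $(2Le^{-c_1n})^{1/2}\le\exp(-\delta^Ce^{2/\delta})$.

It remains to prove \eqref{asym}. In both cases \eqref{Jest} and \eqref{Rest} give $|d-L|+\|R\|_{H^{k+1}}\preceq e^{-2L}$. The function $h-A_\sigma^{-1}\B(0,d)$ has norm $\preceq e^{-2L}$ in $H^s$. By \eqref{fix}, it has norm $\preceq e^{-4L}$ in $H^{s-1}$, and hence $\preceq e^{-3L}$ in $H^k$. By \eqref{Rest}, replacing $\B(0,d)$ with $\frac12q_0^2$ taken at $d=L$ costs $\preceq e^{-3L}$ in $H^k$. Undoing the scaling gives \eqref{asym}.
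\end{proof}

\subsection{Nonexistence}
The last ingredient is the nonvanishing of the Stokes constant of \eqref{abel}.

\begin{lemma}\label{L:abel}
Equation \eqref{abel} has no holomorphic solution on $\{\re\xi<-A,\ |\im\xi|<3\pi/4\}$ for which $e^{-\xi}\mathsf y$ is bounded.
\end{lemma}

\begin{proof}
Given such a solution, put $z=e^{-\xi}$ and $v=z\mathsf y-1$. Then $v$ is bounded and holomorphic for $|z|>e^A$, $|\arg z|<3\pi/4$, and
\[
v+(1+v)v_z=(1+v)^2/z .
\]
In smaller sectors, Cauchy's estimate gives $v_z=O(1/z)$, so $v=O(1/z)$ by the equation. Repeating the argument gives $v=1/z+O(z^{-2})$ in a right half-plane. By Fourier inversion, $v(z)=\int_0^\infty e^{-zt}B(t)\dd t$, where $B$ is continuous and exponentially bounded on $[0,\infty)$. The equation becomes
\[
(1-t)B=1+2\,(1*B)+1*B*B+\tfrac t2\,B*B,
\]
with $*$ denoting convolution on $[0,t]$. On $[0,1)$ this is a Volterra equation with real coefficients, so $B$ is real there. Also $B(0)=1$. Let $t_0\in(0,1]$ be the first zero of $(1-t)B(t)$. Then $B>0$ on $[0,t_0)$, so the right side is at least $1$ at $t_0$. This is a contradiction.
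\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose that there are vortex spikes with $\alpha\le\exp(-e^{(2+\eps)L})$ along a sequence $L\to\infty$. Then Section~\ref{S6} applies. Define
\[
\mathsf y_L(\xi)=\kappa_*Y(it_*+i\xi/\kappa_*).
\]
By \eqref{inner}, each compact subset of $\{\re\xi<-A,\ |\im\xi|<3\pi/4\}$ corresponds to a subset of $\mathcal H_A$ for large $L$. On such a set, Proposition~\ref{P:near} gives $|e^{-\xi}\mathsf y_L-1|\le c_0$. By \eqref{Yt} and Lemma~\ref{L:near},
\[
\frac{\partial\mathsf y_L}{\partial\re\xi}=1-\frac{e^\xi}{\mathsf y_L}+o(1),
\]
and $\partial_{\bar\xi}\mathsf y_L=o(1)$ by Lemma~\ref{L:CR}. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly. The limit is a holomorphic solution of \eqref{abel} on the half-strip, with $|e^{-\xi}\mathsf y-1|\le c_0$. This contradicts Lemma~\ref{L:abel}.
\end{proof}

\begin{thebibliography}{99}

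\bibitem{AM} C.~J. Amick and J.~B. McLeod, \emph{A singular perturbation problem in water waves}, Stability Appl. Anal. Contin. Media, 1 (1991), pp.~127--148.

\bibitem{CV} S.~J. Chapman and J.-M. Vanden-Broeck, \emph{Exponential asymptotics and gravity waves}, J. Fluid Mech., 567 (2006), pp.~299--326.

\bibitem{CVWW} R.~M. Chen, K.~Varholm, S.~Walsh, and M.~H. Wheeler, \emph{Vortex-carrying solitary gravity waves of large amplitude}, arXiv:2404.08074.

\bibitem{EWZ} M.~Ehrnstr\"om, S.~Walsh, and C.~Zeng, \emph{Smooth stationary water waves with exponentially localized vorticity}, J. Eur. Math. Soc., 25 (2023), pp.~1045--1090; arXiv:1907.07335.

\bibitem{FWZ} Z.~Fan, Y.~Wang, and Y.~Zheng, \emph{Smooth stationary water waves with multiple vortex spikes}, arXiv:2610.35129.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, second ed., Springer, 1983.

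\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, second ed., Springer, 1976.

\bibitem{KK} V.~Kozlov and N.~Kuznetsov, \emph{No steady water waves of small amplitude are supported by a shear flow with still free surface}, arXiv:1209.3738.

\bibitem{KS} M.~D. Kruskal and H.~Segur, \emph{Asymptotics beyond all orders in a model of crystal growth}, Stud. Appl. Math., 85 (1991), pp.~129--181.

\bibitem{Le1} H.~Lewy, \emph{Neuer Beweis des analytischen Charakters der L\"osungen elliptischer Differentialgleichungen}, Math. Ann., 101 (1929), pp.~609--619.

\bibitem{Le2} H.~Lewy, \emph{A note on harmonic functions and a hydrodynamical application}, Proc. Amer. Math. Soc., 3 (1952), pp.~111--113.

\bibitem{MM} A.~Malchiodi and M.~Montenegro, \emph{Boundary concentration phenomena for a singularly perturbed elliptic problem}, Comm. Pure Appl. Math., 55 (2002), pp.~1507--1568.

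\bibitem{Ne} A.~I. Neishtadt, \emph{The separation of motions in systems with rapidly rotating phase}, J. Appl. Math. Mech., 48 (1984), pp.~133--139.

\bibitem{SWZ} J.~Shatah, S.~Walsh, and C.~Zeng, \emph{Travelling water waves with compactly supported vorticity}, Nonlinearity, 26 (2013), pp.~1529--1564.

\bibitem{ST} J.~Shelton and P.~H. Trinh, \emph{Exponential asymptotics and the generation of free-surface flows by submerged line vortices}, arXiv:2210.10333.

\bibitem{Va} K.~Varholm, \emph{Solitary gravity-capillary water waves with point vortices}, Discrete Contin. Dyn. Syst., 36 (2016), pp.~3927--3959.

\bibitem{XZZ} F.~Xu, X.~Zhang, and Y.~Zhang, \emph{Global bifurcation of stationary capillary-gravity waves with a spike vortex}, arXiv:2612.44079.

\end{thebibliography}
\end{document}
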